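\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\Kur}{\operatorname{Kur}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\MC}{\operatorname{MC}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\dbar}{\overline{\partial}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newtheorem{defn}{Definition}[section]

\theoremstyle{remark}
\newtheorem{rem}{\rm\bfseries{Remark}}[section]

\begin{document}

\title[Singularities which are not Kuranishi spaces]
{Analytic singularities which are not Kuranishi spaces
of compact complex manifolds}
\author{Claude}
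\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction.}

By a theorem of Kuranishi \cite{Ku1}, \cite{Ku2}, the small deformations
of a compact complex manifold $X$ are parametrized by a germ $\Kur(X)$ of
a complex space. This germ can be very singular, and one may ask whether
{\it every} germ of a complex space is a Kuranishi space, at least up to a
smooth factor. In this note we answer the question in the negative. We
show that, up to a smooth factor, every Kuranishi space is cut out by
{\it computable} holomorphic functions. From this we obtain specific germs
which are not Kuranishi spaces. Among them are a plane curve, a normal
surface, and a surface whose equation is a power series with integer
coefficients. The manifold $X$ may have any dimension and need not be
algebraic or K\"ahler.

Let us recall the earlier work. The first singular examples are due to
Kodaira and Spencer \cite{KS}. Mumford \cite{Mu} and Catanese \cite{Ca}
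found Kuranishi spaces which are nowhere reduced. Ghys \cite{Gh}
identified the Kuranishi spaces of compact quotients of $SL(2,\C)$ with
germs of representation varieties. The strongest realization theorem that
we know in the literature is Murphy's law of Vakil \cite{Va}: every
singularity of finite type over $\Z$ is, up to a smooth factor, the
Kuranishi space of a surface with very ample canonical bundle. For such
surfaces the restriction to $\Z$ is unavoidable, since all their
deformations are seen on a Hilbert scheme. This reason does not apply to a
general compact complex manifold, whose Kuranishi space is constructed by
solving a partial differential equation.

To make our statements as strong as possible, we use a weak notion of
realization. We say that a reduced germ $V$ {\it occurs} if there are a
compact complex manifold $X$ and integers $b,c\geq 0$ such that
$V\times\C^b$ is isomorphic to a union of irreducible components of
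$\Kur(X)_{\red}\times\C^c$. Let $\K\subset\C$ be the field of computable
numbers, that is, of numbers which an algorithm can approximate to any
prescribed accuracy. For a convergent power series $\gamma(t)$ with
$\gamma(0)=0$, let $V_\gamma$ be the germ at $0\in\C^3$ of the surface
\begin{equation}\label{whitney}
xy\,(x-y)\,\bigl(x-(2+t)y\bigr)\,\bigl(x-(4+\gamma(t))y\bigr)=0 .
\end{equation}

\smallskip

\noindent
{\bf Theorem \ref{main}}
{\it
(1) An isolated hypersurface singularity which occurs can be defined by a
polynomial with coefficients in $\K$. In particular, the plane curve
$xy(x-y)(x-\lambda y)=0$ does not occur if $\lambda\notin\K$, and the cone
over a smooth plane cubic does not occur if its $j$-invariant is not in
$\K$.

\noindent
(2) If $V_\gamma$ occurs, the Taylor coefficients of $\gamma$ are computed
by a single algorithm. In particular, $V_\gamma$ does not occur if
$\gamma(t)=\sum_{k\in S}t^k$ for a non-recursive set $S$ of positive
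integers.
}

\smallskip

For instance, $S$ may be the halting set, and $\lambda$ may be
$\sum_{k\in S}3^{-k}$. By Vakil's theorem the curve in (1) does occur for
every algebraic number $\lambda\neq 0,1$. Thus the values of $\lambda$ for
which it occurs form a countable dense set. Our condition is only a
necessary one. We do not characterize the germs which occur, and our
method says nothing about $\lambda=\pi$.

Several ingredients come from elsewhere. Surfaces of the form
(\ref{whitney}), and the use of cross-ratios as their invariants, are due
to Whitney \cite{Wh}, who introduced them as analytic germs which are not
algebraic. The gauge fixing and the finite dimensional reduction in
section 4 are variants of those in \cite{Ku2}. Countable atlases made of
Kuranishi spaces are used by Meersseman \cite{Me}. Countability alone
suggests that a very general singularity should not occur, but it does not
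single out any germ. The computability of semialgebraic integrals, which
we need in section 3, was used by Yoshinaga \cite{Yo} to exhibit a number
which is not a period.

The point to be overcome is that the complex structure of $X$, and hence
its $\dbar$-operator and its Green operator, need not be computable. We
therefore do not center the construction at $X$. We write the
integrability equation with respect to a semialgebraic splitting of the
tangent bundle, which in general is not integrable, and we choose all
auxiliary operators semialgebraic as well. The manifold $X$ then enters
only as a point of the resulting space.

Sections 2 and 3 contain the facts on computability that we use. In
section 4 we construct the computable models (Theorem \ref{model}), and in
section 5 we derive the examples.

\section{Computable holomorphic functions}

In this section we show that some basic operations of local analytic
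geometry preserve computability. For computable analysis in general we
refer to \cite{PR}.

\smallskip
\noindent
{\bf 2.1) Definition and elementary operations.}

A point of $\C^m$ is {\it rational} if its coordinates lie in
$\Q(\sqrt{-1})$, and {\it computable} if they lie in $\K$. The field $\K$
is countable, and it is algebraically closed \cite{Ri}.

\begin{defn}
Let $U\subset\C^m$ be open. A holomorphic map $f:U\to\C^k$ is computable
at $a\in U$ if there are a neighborhood $U'$ of $a$ and an algorithm
which, given a rational point $x\in U'$ and a rational number
$\epsilon>0$, returns a rational point within distance $\epsilon$ of
$f(x)$. We say that $f$ is computable if it is computable at every point
of $U$.
\end{defn}

The point $a$ is not assumed to be computable, and nothing is required of
the algorithm outside $U'$. We only ask that the algorithm exist. Hence it
may use finitely many rational constants, such as radii, upper bounds and
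Lipschitz constants, which we need not know how to find. We use this
freedom throughout.

\begin{lem}\label{oper}
(1) Sums, products, compositions and partial derivatives of computable
functions are computable. So are quotients with nowhere vanishing
denominator.

\noindent
(2) If $f:U\to\C^m$ is computable and its Jacobian at $a$ is invertible,
then the local inverse of $f$ is computable at $f(a)$.

\noindent
(3) The Taylor coefficients $c_I$ of a computable function at a computable
point lie in $\K$. At a rational point, there is a single algorithm which
computes $c_I$ to within $\epsilon$ from $I$ and $\epsilon$.
\end{lem}

\begin{proof}
Holomorphic functions are locally Lipschitz. Therefore we can evaluate a
computable function at any point which we can approximate. This settles
compositions, and shows that values at computable points lie in $\K$. A
difference quotient with step $h$ differs from the partial derivative by
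at most $C|h|$, locally uniformly. The rest of (1) is clear, and the first
assertion of (3) follows.

For (2), take an open ball $B\ni a$ with rational center and radius, and a
rational $c>0$, such that $|f(x)-f(x')|\geq c|x-x'|$ on $B$. Given a
rational $y\in f(B)$, search through the rational points of $B$ for a
point $x$ with $|f(x)-y|<c\epsilon$. The search terminates, and
$|x-f^{-1}(y)|<\epsilon$.

For the second assertion of (3), write $c_I$ as a Cauchy integral over a
fixed small torus. The integrand has a Lipschitz bound which is explicit
in $I$, so Riemann sums approximate the integral with a known error.
\end{proof}

\begin{lem}\label{cont}
If $U$ is connected and a holomorphic function $f$ on $U$ is computable at
one point, then $f$ is computable.
\end{lem}

\begin{proof}
The set $U_0$ of points at which $f$ is computable is open. Let $b\in U$
be in its closure. Choose a rational $r>0$ such that $U$ contains the
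closed polydisc of radius $4r$ about $b$, and a rational point $a\in U_0$
in the polydisc of radius $r$ about $b$. The Taylor coefficients of $f$ at
$a$ satisfy $|c_I|\leq C(3r)^{-|I|}$. By Lemma \ref{oper} (3), we can sum
the Taylor series to any accuracy on the polydisc of radius $2r$ about
$a$. Hence $b\in U_0$.
\end{proof}

\smallskip
\noindent
{\bf 2.2) Computable analytic sets.}

A {\it computable space} is a closed complex subspace of an open set of
$\C^m$ whose ideal is generated by finitely many computable functions. Its
underlying set is a {\it computable set}. A {\it computable chart} is a
system of local coordinates which are computable functions. A point $a$ of
a computable set $A$ is {\it good} if there is a computable chart around
$a$ in which $A$ is a coordinate subspace $\{x_{p+1}=\dots=x_m=0\}$.

\begin{lem}\label{good}
The good points of a computable set $A$ form an open dense subset of $A$.
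In particular, the computable points of $A$ are dense in $A$.
\end{lem}

\begin{proof}
Openness is clear. Let $f_1,\dots,f_k$ be computable equations of $A$, and
let $U'$ be an open set meeting $A$. Consider the open sets
$U''\subset U'$ which meet $A$ and carry a computable chart such that
\[
A\cap U''\subset N=\{x_{p+1}=\dots=x_m=0\}.
\]
They exist for $p=m$. Choose one with $p$ minimal, and let
$a\in A\cap U''$.

Suppose that some $f_i|_N$ is not identically zero near $a$. Then there is
a multi-index $I$ such that $\partial^I(f_i|_N)$ does not vanish
identically on $A\cap U''$. Take $|I|$ minimal. Since $|I|\geq 1$, we can
write $\partial^I(f_i|_N)=\partial g/\partial x_j$ with $j\leq p$, where
$g(x_1,\dots,x_p)$ is a derivative of order $|I|-1$. The function $g$ is
computable and vanishes on $A\cap U''$. Near a point of $A\cap U''$ where
$\partial g/\partial x_j\neq 0$, we may replace the coordinate $x_j$ by
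$g$. This contradicts the minimality of $p$. Thus $A=N$ near $a$, and $a$
is good.

By Lemma \ref{oper}, the points of $N$ with rational coordinates in the
chart are computable. This gives the last assertion.
\end{proof}

The next proposition allows us to pass to reductions and to irreducible
components.

\begin{prop}\label{hyper}
Let $Z$ be a computable space, $z\in Z$, and let $(A,z)$ be a union of
irreducible components of the germ $(Z_{\red},z)$. Suppose that $(A,z)$ is
isomorphic to a singular hypersurface germ of dimension $p$. Then there
are a point $z_0\in\C^{p+1}$ and a reduced computable function $w$ near
$z_0$ such that $(A,z)\cong(\{w=0\},z_0)$.
\end{prop}

\begin{proof}
The germ $A$ has pure dimension $p$ and embedding dimension $p+1$. Hence a
general linear map $(\pi,\ell):\C^m\to\C^p\times\C$ embeds $A$, and
$\pi|_A$ is finite. We choose such a map with rational coefficients. For a
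suitable representative, $\pi:A\to\Delta$ is a branched covering of a
polydisc. The image of $A$ has the reduced equation
\[
w(x,y)=\prod_{a\in A\cap\pi^{-1}(x)}\bigl(y-\ell(a)\bigr).
\]
Here the formula is meant for $x$ outside the branch locus, and the
coefficients of this polynomial in $y$ extend holomorphically to $\Delta$.

The points of $A$ which lie on no other component of $Z_{\red}$ form a set
which is dense in $A$ and open in $Z_{\red}$. By Lemma \ref{good}, those
among them which are good for $Z$ form an open dense subset $A'$ of $A$.
Over a small open subset of $\Delta$ the covering is trivial, and it has
finitely many sheets. So there is a point $x_0$ outside the branch locus
whose whole fiber lies in $A'$. The local sections of $\pi|_A$ at $x_0$
are computable by Lemma \ref{oper} (2). Hence the coefficients of $w$ are
computable at $x_0$. By Lemma \ref{cont} they are computable on $\Delta$.
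\end{proof}

\section{Nash sections and Sobolev spaces}

Here we prepare a version of Lemma \ref{oper} (2) for nonlinear
differential operators.

\smallskip
\noindent
{\bf 3.1) Nash data.}

In this note, {\it Nash} means smooth and semialgebraic, defined over the
real algebraic numbers. Every closed smooth manifold is diffeomorphic to a
Nash submanifold of a Euclidean space; see \cite{Na}, and \cite{CS} for
the field of definition. Fix a closed Nash submanifold $M\subset\R^N$. Let
$\nabla_j$ denote differentiation along the orthogonal projection of
$\partial/\partial x_j$ to $TM$.

A complex valued Nash function on $M$ is specified by a formula in the
language of ordered rings, and we use such formulas as inputs of
algorithms. From formulas for $f$ and $g$ one can write down formulas for
$f+g$, $fg$, $\overline f$ and $\nabla_jf$.

\begin{lem}\label{integral}
There is an algorithm which computes $\int_Mf$ to any prescribed accuracy
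from a formula for a Nash function $f$.
\end{lem}

\begin{proof}
Cut $M$, once and for all, into finitely many semialgebraic pieces defined
over $\Q$, each of which projects injectively to a coordinate plane of
dimension $\dim M$ with Jacobian bounded away from zero. The real and
imaginary parts of the integral then become sums and differences of
volumes of bounded semialgebraic sets with known formulas. Such sets are
Jordan measurable. By Tarski's theorem \cite{Ta} we can find a bound for
such a set, and decide whether a rational cube meets it or is contained in
it. Thus we can compute upper and lower bounds which converge to its
volume.
\end{proof}

A {\it Nash bundle} $E\subset M\times\C^k$ is the image of an idempotent
matrix of Nash functions. Exterior powers and homomorphism bundles of Nash
bundles are Nash bundles. A {\it Nash operator} between two of them is a
first order differential operator $\sum_ja_j\nabla_j$, where the $a_j$ are
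matrices of Nash functions. By the Stone--Weierstrass theorem, every first
order symbol is a uniform limit of symbols of Nash operators.

Let $W^s(E)$ be the Sobolev space with the inner product
\[
\langle u,v\rangle_s=\sum_{|I|\leq s}\int_M
\langle\nabla_Iu,\nabla_Iv\rangle .
\]
By Lemma \ref{integral}, we can compute inner products of Nash sections.
The projections to $E$ of polynomial maps with rational coefficients form
a sequence of Nash sections, which is listed by an algorithm and is dense
in every $W^s(E)$.

\smallskip
\noindent
{\bf 3.2) Local inverses.}

\begin{defn}
A continuous complex polynomial map $F:W^s(E)\to W^{s'}(E')$ is effective
if there is an algorithm which, given a Nash section $v$, expresses $F(v)$
as a finite linear combination of Nash sections and computes the
coefficients to any prescribed accuracy.
\end{defn}

Polynomial differential operators with Nash coefficients are effective
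whenever they are continuous. So are the operators
$v\mapsto\langle v,a\rangle_s\,b$ with $a,b$ Nash, and the orthogonal
projection to a subspace spanned by finitely many Nash sections.

\begin{prop}\label{inverse}
Let $\Psi:W^s(E)\to W^{s'}(E')$ be effective, and suppose that its
derivative at a point $\varphi_*$ is invertible. Let $y_1,\dots,y_m$ be
linearly independent Nash sections of $E'$ whose span $L\cong\C^m$
contains $z=\Psi(\varphi_*)$. Let $\sigma$ be the restriction to $L$ of
the local inverse of $\Psi$. Then, for every effective map
$F:W^s(E)\to W^{s''}(E'')$ and every Nash section $e$ of $E''$, the
holomorphic function
\[
y\longmapsto\langle F(\sigma(y)),e\rangle_{s''}
\]
is computable at $z$.
\end{prop}

\begin{proof}
Choose an open ball $B\ni\varphi_*$ with a Nash center and a rational
radius, and a rational $c>0$, such that $\Psi$ is biholomorphic on $B$ and
\[
\|\Psi(u)-\Psi(v)\|_{s'}\geq c\,\|u-v\|_s\qquad(u,v\in B).
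\]
Let $y$ be a rational point of $L\cap\Psi(B)$. It is a Nash section. For a
Nash section $v$, the conditions
\[
v\in B,\qquad\|\Psi(v)-y\|_{s'}<c\epsilon
\]
are strict inequalities between numbers which we can compute. They hold
for all $v$ near $\sigma(y)$. So a search through our dense sequence finds
such a $v$, and then $\|v-\sigma(y)\|_s<\epsilon$. Since $F$ is Lipschitz
on $B$, the number $\langle F(v),e\rangle_{s''}$ differs from the required
value by at most $C\epsilon$, where $C$ does not depend on $y$ or
$\epsilon$.
\end{proof}

\section{Computable models of Kuranishi spaces}

We first recall the property of $\Kur(X)$ that we use. For an Artin local
$\C$-algebra $R$ with maximal ideal $\mathfrak m$ and residue field $\C$,
put
\[
\MC_X(R)=\Bigl\{\mu\in A^{0,1}(X,T^{1,0})\otimes\mathfrak m\ \Big|\
\dbar\mu+\tfrac12[\mu,\mu]=0\Bigr\}.
\]
The equation says that the graph of $\mu$ is closed under the Lie bracket.
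The group $\exp(A^{0}(X,T^{1,0})\otimes\mathfrak m)$ acts on $\MC_X(R)$,
and we denote the set of orbits by $\Def_X(R)$. The formal completion of
$\Kur(X)$ is a hull of $\Def_X$ in the sense of \cite{Sch}; see \cite{GM}.
In other words, it has a formally smooth morphism to $\Def_X$ which is
bijective on tangent spaces.

\begin{thm}\label{model}
For every compact complex manifold $X$, there are a computable space $Z$,
a point $z\in Z$ and an integer $a\geq0$ such that
\[
(Z,z)\cong\Kur(X)\times(\C^a,0).
\]
\end{thm}

We divide the proof into five steps. Let $n=\dim_\C X$ and $s=n+3$. We
identify the smooth manifold underlying $X$ with a Nash submanifold
$M\subset\R^N$.

\smallskip\noindent
{\bf Step 1.} \ \ The integrability equation.

Let $P(x)$ be the endomorphism of $\C^N$ which projects to $T^{0,1}_x$
along the sum of $T^{1,0}_x$ and the complexified normal space.
Approximate $P$ uniformly by a polynomial matrix with rational
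coefficients, and multiply that matrix on both sides by the orthogonal
projection to $TM\otimes\C$. The spectral projection of the resulting
matrix for the eigenvalues near $1$ is Nash and close to $P$. Its image,
and its kernel in $TM\otimes\C$, give a splitting
\[
TM\otimes\C=E_0\oplus E_1
\]
into Nash bundles, such that $T^{0,1}$ is the graph of a smooth
homomorphism $\varphi_0:E_0\to E_1$. Put $F_k=\Hom(\Lambda^kE_0,E_1)$.

For a section $\varphi$ of $F_1$, let $T_\varphi$ be its graph, which is
the kernel of $\pr_1-\varphi\circ\pr_0$. Define a section $\Phi(\varphi)$
of $F_2$ by
\[
\Phi(\varphi)(v,w)=(\pr_1-\varphi\circ\pr_0)\,
[\,v+\varphi v,\ w+\varphi w\,].
\]
Then $T_\varphi$ is closed under the bracket if and only if
$\Phi(\varphi)=0$. The expression $\Phi(\varphi)$ is a polynomial of
degree at most three in $\varphi$ and its first derivatives, with Nash
coefficients. Its constant term need not vanish. Since $W^{s-1}$ is closed
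under multiplication, $\Phi:W^s(F_1)\to W^{s-1}(F_2)$ is effective.

Suppose that $\varphi$ is smooth, is $C^0$-close to $\varphi_0$, and
satisfies $\Phi(\varphi)=0$. Then $T_\varphi$ is the bundle of
$(0,1)$-vectors of a complex structure. The isomorphisms
$E_0\cong T_\varphi$ and $E_1\cong(TM\otimes\C)/T_\varphi$ identify the
Dolbeault complex of its holomorphic tangent bundle with an elliptic
complex
\[
C^\infty(F_0)\stackrel{d_0^\varphi}{\longrightarrow}
C^\infty(F_1)\stackrel{d_1^\varphi}{\longrightarrow}
C^\infty(F_2)\longrightarrow\cdots .
\]
For $v,w\in C^\infty(T_\varphi)$ we have, modulo $T_\varphi$,
\[
(d_0^\varphi\xi)(v)=[v,\xi],\qquad
(d_1^\varphi\delta)(v,w)=[v,\delta w]+[\delta v,w]-\delta[v,w].
\]
Hence $d_1^\varphi$ is the derivative of $\Phi$ at $\varphi$. Also, pulling
back by the flow of a vector field $\xi$ changes $\varphi$, to first
order, by $-d_0^\varphi\xi$, where $\xi$ is taken modulo $T_\varphi$. The
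symbols of $d_0^\varphi$ and $d_1^\varphi$ depend only on the values of
$\varphi$.

Choose Nash operators
\[
\Gamma:F_1\to F_0,\qquad D_0:F_0\to F_1,\qquad D_1:F_2\to F_1
\]
whose symbols are close to those of $(d_0^{\varphi_0})^*$,
$d_0^{\varphi_0}$ and $(d_1^{\varphi_0})^*$, respectively. If the
approximation is good enough, the following holds for every $\varphi$ as
above which is sufficiently $C^0$-close to $\varphi_0$.

\smallskip\noindent
{\bf Condition (E).} \ \
The operators $\Gamma d_0^\varphi$ and $D_1d_1^\varphi+D_0\Gamma$ are
elliptic of index zero.

\smallskip\noindent
Indeed, their symbols are close to those of the Laplacians of the complex
$d^{\varphi_0}_\bullet$.

\smallskip\noindent
{\bf Step 2.} \ \ The gauge condition.

\begin{lem}\label{gauge}
There are a smooth section $\varphi_*$ of $F_1$ and a subspace
$L_0\subset C^\infty(F_0)$ spanned by finitely many Nash sections, with
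the following properties.
\begin{itemize}
\item $T_{\varphi_*}$ is the pull-back of $T_{\varphi_0}$ by a
diffeomorphism, and $\varphi_*$ satisfies Condition {\rm (E)}.
\item $\Gamma\varphi_*\in L_0$.
\item $\Gamma d_0^{\varphi_*}\bigl(C^\infty(F_0)\bigr)+L_0=C^\infty(F_0)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\rho$ be the retraction of a tubular neighborhood onto $M$. For a
small real vector field $\xi\in W^{s+2}(TM)$, the map
$f_\xi(x)=\rho(x+\xi(x))$ is a diffeomorphism of class $C^3$. The
pull-back of $T_{\varphi_0}$ by $f_\xi$ is the graph of a section
$\varphi_\xi$. Since $\varphi_0$ is smooth, $\varphi_\xi(x)$ is a smooth
function of $x$ and the $1$-jet of $\xi$ at $x$. Therefore
\[
G(\xi)=\Gamma\varphi_\xi
\]
is a $C^1$ map from a neighborhood of $0$ in $W^{s+2}(TM)$ to $W^s(F_0)$.
Its derivative at $0$ is $-\Gamma d_0^{\varphi_0}$, composed with the real
isomorphism $TM\cong(TM\otimes\C)/T_{\varphi_0}$. This is a Fredholm
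operator.

Nash sections are dense, so finitely many of them span a subspace $L_0'$
which maps onto the cokernel. By the implicit function theorem, the map
$(\xi,y)\mapsto G(\xi)+y$, where $y\in L_0'$, sends every neighborhood of
$(0,0)$ onto a neighborhood of $G(0)$. Using density once more, we find an
arbitrarily small $\xi$ and an element $y\in L'_0$ such that $G(\xi)+y$ is
a Nash section $\psi$. Then $\xi$ is a $C^3$ solution of the second order
system $G(\xi)=\psi-y$. This system has smooth data and is elliptic for
small $\xi$. Hence $\xi$ is smooth.

Put $\varphi_*=\varphi_\xi$. For small $\xi$ it satisfies Condition (E).
Let $L_0$ be spanned by $L_0'$, by $\psi$, and by finitely many Nash
sections which span the cokernel of $\Gamma d_0^{\varphi_*}$. The first
two properties are clear, and the third follows from elliptic regularity.
\end{proof}

From now on we regard $X$ as $M$ with the complex structure
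$T_{\varphi_*}$. The section $\varphi_*$ need not be computable in any
sense. What matters is that it solves the equations
\begin{equation}\label{system}
\Phi(\varphi)=0,\qquad\Gamma\varphi\in L_0,
\end{equation}
which involve Nash data only.

\smallskip\noindent
{\bf Step 3.} \ \ Reduction to finite dimension.

By Condition (E), the operator
$D_1d_1^{\varphi_*}+D_0\Gamma:W^s(F_1)\to W^{s-2}(F_1)$ becomes invertible
after we add an operator
$\varphi\mapsto\sum_j\langle\varphi,a_j\rangle_s\,b_j$ of finite rank.
Invertibility is an open condition, so we may take $a_j$ and $b_j$ to be
Nash sections. Define
\[
\Psi(\varphi)=D_1\Phi(\varphi)+D_0\Gamma\varphi
+\sum_j\langle\varphi,a_j\rangle_s\,b_j .
\]
This is an effective map $W^s(F_1)\to W^{s-2}(F_1)$ whose derivative at
$\varphi_*$ is invertible. Let $L$ be the span of $D_0L_0$ and the $b_j$.
It has a finite basis of Nash sections. The equations (\ref{system}) imply
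\begin{equation}\label{inL}
\Psi(\varphi)\in L .
\end{equation}
In particular, $z=\Psi(\varphi_*)$ lies in $L$. Let $\sigma$ be the
restriction to $L$ of the local inverse of $\Psi$.

Let $\Pi$ be the orthogonal projection of $W^{s-1}(F_0)$ to $L_0$.
Consider the germs at $z$ of the functions
\[
\bigl\langle\Phi(\sigma(y)),e\bigr\rangle_{s-1},\qquad
\bigl\langle(1-\Pi)\Gamma\sigma(y),e'\bigr\rangle_{s-1},
\]
where $e$ and $e'$ run over the Nash sections of $F_2$ and $F_0$. Each of
them is computable by Proposition \ref{inverse}. Since $\mathcal O_{L,z}$
is noetherian, finitely many of them generate the ideal generated by all.
We let $Z$ be the computable space which these finitely many functions
define near $z$.

\smallskip\noindent
{\bf Step 4.} \ \ Formal versality.

For an Artin algebra $R$ as above, let $Z(R)$ be the set of morphisms
$\Spec R\to(Z,z)$. The map $\Psi$ induces a bijection
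\[
\varphi_*+W^s(F_1)\otimes\mathfrak m\longrightarrow
z+W^{s-2}(F_1)\otimes\mathfrak m .
\]
The implication from (\ref{system}) to (\ref{inL}) remains true over $R$,
and Nash sections are dense. Therefore $\sigma$ identifies $Z(R)$ with the
set
\begin{equation}\label{points}
\bigl\{\varphi\in\varphi_*+W^s(F_1)\otimes\mathfrak m\ \big|\
\Phi(\varphi)=0,\ \Gamma\varphi\in L_0\otimes R\bigr\}.
\end{equation}

Every $\varphi$ in (\ref{points}) is smooth. To see this, expand
$\varphi-\varphi_*$ in a basis of $\mathfrak m$ adapted to the powers of
$\mathfrak m$. By (\ref{inL}), the derivative of $\Psi$ at $\varphi_*$
sends each coefficient to the sum of an element of $L$ and a differential
polynomial in $\varphi_*$ and the coefficients of lower order. This
derivative is the sum of an elliptic operator and an operator with smooth
values. So the coefficients are smooth by induction.

For a smooth $\varphi\equiv\varphi_*$ modulo $\mathfrak m$, we can write
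$T_\varphi$ in a unique way as the graph of an element
$\mu\in A^{0,1}(X,T^{1,0})\otimes\mathfrak m$, and conversely. Under this
correspondence the equation $\Phi(\varphi)=0$ becomes the equation which
defines $\MC_X(R)$. Thus $Z(R)$ is the subset of $\MC_X(R)$ on which
$\Gamma\varphi\in L_0\otimes R$, and we obtain a morphism of functors
$Z\to\Def_X$.

\begin{lem}\label{smooth}
The morphism $Z\to\Def_X$ is formally smooth.
\end{lem}

\begin{proof}
Let $R'\to R$ be a surjection whose kernel $I$ is annihilated by the
maximal ideal of $R'$. Take $\varphi\in Z(R)$ and a lift of its class to
$\Def_X(R')$. The gauge group over $R'$ maps onto the gauge group over
$R$. Hence the lifted class has a representative $\varphi'\in\MC_X(R')$
which reduces to $\varphi$. The image of $\Gamma\varphi'$ in
$(C^\infty(F_0)/L_0)\otimes R'$ then lies in
$(C^\infty(F_0)/L_0)\otimes I$. By the third property in Lemma
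\ref{gauge}, it equals the image of $\Gamma d_0^{\varphi_*}\xi$ for some
$\xi\in A^0(X,T^{1,0})\otimes I$. Now $\varphi'-d_0^{\varphi_*}\xi$ is
gauge equivalent to $\varphi'$, reduces to $\varphi$, and belongs to
$Z(R')$.
\end{proof}

\smallskip\noindent
{\bf Step 5.} \ \ Comparison with $\Kur(X)$.

We work first with formal completions. Since $\Kur(X)\to\Def_X$ is
formally smooth, the morphism $Z\to\Def_X$ lifts to $Z\to\Kur(X)$. By
Lemma \ref{smooth} the lift is surjective on tangent spaces. Adding $a$
suitable functions on $Z$, we get a morphism
\[
i:Z\to\Kur(X)\times\C^a
\]
over $\Def_X$ which is bijective on tangent spaces. Hence $i$ is a closed
immersion. By Lemma \ref{smooth}, the identity of $Z$ extends to a
morphism $r:\Kur(X)\times\C^a\to Z$ over $\Def_X$. The endomorphism
$i\circ r$ is bijective on the tangent space, so it is an automorphism.
Therefore $i$ is an isomorphism of formal germs. By Artin's approximation
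theorem \cite{Ar}, analytic germs with isomorphic completions are
isomorphic. This completes the proof of Theorem \ref{model}.

\section{Singularities which do not occur}

Theorem \ref{model} does not say that the point $z$ is computable, so the
Taylor coefficients of the equations of $Z$ at $z$ may well lie outside
$\K$. In each of the arguments below we first move to a nearby point,
using Lemma \ref{good}.

\begin{thm}\label{main}
(1) An isolated hypersurface singularity which occurs can be defined by a
polynomial with coefficients in $\K$. In particular, the plane curve
$xy(x-y)(x-\lambda y)=0$ does not occur if $\lambda\notin\K$, and the cone
over a smooth plane cubic does not occur if its $j$-invariant is not in
$\K$.

\noindent
(2) If $V_\gamma$ occurs, the Taylor coefficients of $\gamma$ are computed
by a single algorithm. In particular, $V_\gamma$ does not occur if
$\gamma(t)=\sum_{k\in S}t^k$ for a non-recursive set $S$ of positive
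integers.
\end{thm}

\begin{proof}
Let $V=\{f=0\}\subset(\C^k,0)$ be a reduced singular hypersurface germ
which occurs. The product of a computable space with $\C^c$ is computable.
So, by Theorem \ref{model} and Proposition \ref{hyper}, there are an
integer $a\geq 0$ and a reduced computable function $w$ near a point
$z_0\in\C^{k+a}$ such that
\[
(\{w=0\},z_0)\cong V\times(\C^a,0).
\]
Both sides have embedding dimension $k+a$. Hence the isomorphism extends
to a biholomorphic map $h=(h_1,h_2)$ from a neighborhood of $z_0$ to a
neighborhood of $0$ in $\C^k\times\C^a$, and
\begin{equation}\label{unit}
w=(\text{unit})\cdot f\circ h_1 .
\end{equation}
The map $h$ need not be computable. However, the singular locus
$\Sigma=\{w=dw=0\}$ is a computable set.

\smallskip\noindent
{\bf Case 1: $V$ has an isolated singularity.} \ \
After shrinking the neighborhood, we have $\Sigma=h_1^{-1}(0)$. By Lemma
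\ref{good}, $\Sigma$ contains a computable point $z_1$. Choose an
injective linear map $\iota:\C^k\to\C^{k+a}$ with rational coefficients
whose image is transversal to $\Sigma$ at $z_1$, and put
$g(x)=w(z_1+\iota x)$. The map $x\mapsto h_1(z_1+\iota x)$ is an
automorphism of the germ $(\C^k,0)$. By (\ref{unit}), the germ $\{g=0\}$
is isomorphic to $V$. The Taylor coefficients of $g$ lie in $\K$ by Lemma
\ref{oper} (3). An isolated hypersurface singularity is finitely
determined, see \cite[Chapter I, \S 2.2]{GLS}. So a Taylor polynomial of
$g$ of sufficiently high degree also defines $V$.

If $f$ is homogeneous, then the homogeneous part of $g$ of lowest degree
is a nonzero multiple of $f$ after a linear change of variables. It has
coefficients in $\K$, and $\K$ is algebraically closed. For four
concurrent lines it follows that their cross-ratio lies in $\K$. For a
smooth plane cubic it follows that the $j$-invariant lies in $\K$. This
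proves (1).

\smallskip\noindent
{\bf Case 2: $V=V_\gamma$.} \ \
Write $h_1=(x,y,t)$. We shrink the neighborhood so that $t$ stays in the
disc of convergence of $\gamma$ and the five lines in (\ref{whitney}) are
distinct. Then $\Sigma=\{x=y=0\}$, and $t|_\Sigma$ is a submersion.

By Lemma \ref{good}, some point of $\Sigma$ has a computable chart
$(u,v,\tau)$, with $\tau\in\C^{a+1}$, in which $\Sigma=\{u=v=0\}$. The
function $w$ vanishes to order five along $\Sigma$. Let $w_5(u,v;\tau)$ be
its part of degree five in $(u,v)$. The coefficients of this binary form
are partial derivatives of $w$, so they are computable functions of
$\tau$. By (\ref{unit}), the linear map
$\partial(x,y)/\partial(u,v)$ at $(0,0,\tau)$ carries the five roots of
$w_5(\,\cdot\,;\tau)$ to the points
\[
x/y=0,\quad\infty,\quad 1,\quad 2+t(\tau),\quad 4+\gamma(t(\tau))
\]
of the projective line. In particular the roots are simple. After a
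rational linear change of $(u,v)$ and a further shrinking, we may assume
that none of them lies at $v=0$. By Lemma \ref{oper} (2), each root $u/v$
is then a computable function of $\tau$. Projective transformations
preserve cross-ratios. Therefore $t(\tau)$ and $\gamma(t(\tau))$ are
computable functions of $\tau$.

Restrict these two functions to a line through two rational points of the
$\tau$-space, chosen so that $dt$ does not vanish identically on it. By
Lemma \ref{oper} (2), $\gamma$ is computable at some point of its disc of
convergence. By Lemma \ref{cont} it is computable at $0$. Lemma \ref{oper}
(3) now gives an algorithm for its Taylor coefficients. If all of them are
$0$ or $1$, then computing the $k$-th one to within $1/3$ decides which of
the two it is. This proves (2).
\end{proof}

Since $\K$ is countable, we obtain the following.

\begin{cor}
Only countably many isomorphism classes of isolated hypersurface
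singularities occur.
\end{cor}

Theorem \ref{model} also restricts the nilpotent structure of a Kuranishi
space whose reduction is smooth.

\begin{cor}
Let $R$ be an Artin local $\C$-algebra. If
$\Kur(X)\times\C^c\cong\Spec R\times\C^b$ for some compact complex
manifold $X$ and some $b,c\geq 0$, then $R$ is defined over $\K$.
\end{cor}

\begin{proof}
By Theorem \ref{model}, there is a computable space $Z\subset\C^m$ which
is isomorphic to the product of $\Spec R$ and a ball. Take a computable
point $z_1\in Z$, by Lemma \ref{good}. Let $H$ be an affine subspace
through $z_1$, with rational direction, which is complementary to the
tangent space of the manifold $Z_{\red}$. The linear equations of $H$,
together with the projection to $\Spec R$, give another product
decomposition of $(Z,z_1)$. Hence $(Z\cap H,z_1)\cong\Spec R$. This germ
is defined in $H$ by power series with coefficients in $\K$. Since $R$ has
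finite length, we may replace them by their Taylor polynomials together
with a power of the maximal ideal.
\end{proof}

\begin{rem}
A non-computable cross-ratio can appear in a Kuranishi space, provided
that it varies. The threefold $xy(x-y)(x-ty)=0$ in $\C^3\times\C$ is
defined over $\Z$, and its transversal sections along $x=y=0$ realize
every value of $\lambda$. Theorem \ref{main} (1) excludes a cross-ratio
which is non-computable and constant. Theorem \ref{main} (2) excludes a
non-computable relation between two cross-ratios which vary.
\end{rem}

\end{document}
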